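\documentclass{amsart}
\usepackage{a4wide,amssymb,hyperref}

\title[Symbolic codings of toral translations]{A short proof that the Pisot condition yields symbolic codings of toral translations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{$S$-adic dynamical systems; multidimensional continued fraction algorithms; Rauzy fractals; toral translations; purely discrete spectrum}
\subjclass[2020]{37B10, 37A30, 11K50, 28A80}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\tr}[1]{{}^t\!#1}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
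\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bsigma}{\boldsymbol{\sigma}}
\newcommand{\bphi}{\boldsymbol{\varphi}}
\newcommand{\bl}{\boldsymbol{\ell}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bone}{\mathbf{1}}
\newcommand{\bzero}{\mathbf{0}}

\begin{document}
\begin{abstract}
Berth\'e, Steiner, and Thuswaldner proved that, under the Pisot condition, almost every unimodular $S$-adic shift is a natural coding of a toral translation, provided that a suitable periodic directive sequence has purely discrete spectrum. We give a short, self-contained proof of their theorem. It replaces coincidence conditions by a dimension count for translates of the indicator functions of Rauzy fractals. The periodic sequence is never used, so the conclusion holds under the Pisot condition alone.
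\end{abstract}

\maketitle

\section{Introduction}

An irrational rotation of the circle is coded by a Sturmian shift \cite{MH40}, and the continued fraction of the angle tells how to build this shift from substitutions. Rauzy \cite{Rau82} found a similar coding for one translation of~$\TT^2$, with a partition into three fractal pieces. To reach almost all translations, one runs a multidimensional continued fraction algorithm, replaces its matrices by substitutions, and studies the resulting $S$-adic shift. If the second Lyapunov exponent is negative, which is called the \emph{Pisot condition}, then this shift has a bounded Rauzy fractal that covers the torus. The difficulty is to show that it covers the torus only once.

Berth\'e, Steiner, and Thuswaldner \cite{BST23} showed this for almost every directive sequence, assuming that some periodic Pisot sequence has positive range and purely discrete spectrum. They convert the spectral hypothesis into a coincidence condition by the theory of Barge and Kwapisz \cite{BK06}, carry this condition over to typical sequences, and then apply the tiling theory of \cite{BST19}. In parallel, Pytheas Fogg and No\^us \cite{PFN20} obtained a result of the same kind for finite sets of substitutions, starting from what they call a seed point. More recently, Berth\'e, M\"ullner, Nagai, Steiner, and Thuswaldner \cite{BMNST26} gave a shorter route to purely discrete spectrum, which also covers nonunimodular substitutions. It rests on the super coincidence condition and on a diffraction criterion of Gou\'er\'e, and it works without Rauzy fractals.

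The proof given here uses none of these results. It yields the following statement, whose precise form is Theorem~\ref{t:main}.

\begin{theoremA}
Under the Pisot condition, almost every unimodular $S$-adic shift on $d$ letters is a bounded natural coding of a minimal translation on~$\TT^{d-1}$, with respect to the subtiles of its Rauzy fractal. In particular, it has purely discrete spectrum.
\end{theoremA}

This contains all four versions of the main theorem of \cite{BST23}; see Remark~\ref{r:four}. For a constant directive sequence, it gives the unimodular case of the Pisot substitution conjecture. We claim no priority for that consequence or for the removal of the periodic sequence. According to \cite[Remark~1.1]{BMNST26}, several proofs of the substitutive and $S$-adic Pisot conjectures, obtained with AI tools, have recently been put forward; an earlier claim in the substitutive case is \cite{Nak24}. That remark prompted us to try to dispense with the periodic sequence. We have not seen the manuscripts it lists, so we cannot compare our argument with theirs or exclude an overlap.

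The idea is as follows. Let $f_1,\dots,f_d$ be the indicator functions of the subtiles. Their translates satisfy a linear relation that comes from the exchange of domains. Since the volumes of the subtiles are rationally independent, the translates of any $d-1$ of these functions are linearly independent. A dimension count turns this into a local statement, valid on a large ball. We apply it to the subdivision of a subtile near an interior point and find that the subdivision uses \emph{all} small tiles available there. This leaves no room for a second layer.

The preparatory steps follow known lines. The prefix estimate comes from \cite{DT89,BD14}. The map onto the Rauzy fractal, familiar from \cite{Rau82,CS01}, is obtained by the argument of Gottschalk and Hedlund \cite{GH55}. The comparison of volumes adapts the Perron--Frobenius argument of \cite{AI01,SW02}, and the multiple tiling is that of \cite{IR06,BST19}. Recurrence to a fixed block followed by a well-behaved tail is borrowed from \cite{BST19,BST23}. In Section~\ref{s:translates}, the polynomials $c_j$ and $b_{ij}$ encode the dual substitution of \cite{AI01} and its boundary \cite{SAI01}. The closest precedents we know for Lemmas~\ref{l:indep} and~\ref{l:count} are Tijdeman's complexity bound for rationally independent frequencies \cite{Tij99} and the dimension count in the linear Garden of Eden theorem \cite{CC06}. All steps are proved below. From outside we need only Oseledets' theorem, the Kronecker--Weyl theorem, and basic measure and ergodic theory.

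\subsection*{Outline of the paper}
Section~\ref{s:setting} fixes the terminology, and Section~\ref{s:results} states the results. Section~\ref{s:prep} constructs the Rauzy fractals and computes their volumes up to a common factor~$q$. In Section~\ref{s:proofs}, we show that $q=1$ and deduce the theorem. Section~\ref{s:ex} contains examples.

\section{Mise en sc\`ene}\label{s:setting}

The definitions agree with those of \cite{BST23}. Throughout, $d\ge2$, $\cA=\{1,\dots,d\}$, and $\|\cdot\|$ is the $1$-norm on~$\RR^d$ or the associated operator norm.

\subsection{Directive sequences and the Pisot condition}
For a word $v\in\cA^*$, let $\bl(v)\in\NN^d$ be its vector of letter counts. We write $p\preceq v$ if $p$ is a prefix of~$v$, and $p\prec v$ if it is a proper prefix. The incidence matrix $M_\sigma$ of a substitution~$\sigma$ has the columns $\bl(\sigma(j))$. Let $\cS_d$ be the countable discrete set of substitutions over~$\cA$ with $|\det M_\sigma|=1$. The shift map on any sequence space is denoted by~$\Sigma$.

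For a \emph{directive sequence} $\bsigma=(\sigma_n)\in\cS_d^\NN$, put $\sigma_{[k,n)}=\sigma_k\circ\dots\circ\sigma_{n-1}$, $M_n=M_{\sigma_n}$, and $M_{[k,n)}=M_k\cdots M_{n-1}$. The language $L_{\bsigma}$ consists of the factors of the words $\sigma_{[0,n)}(j)$, and $X_{\bsigma}\subset\cA^\NN$ consists of the sequences with all factors in~$L_{\bsigma}$. The cylinder $[v]$ is the set of elements of~$X_{\bsigma}$ that begin with~$v$. A probability vector~$\bu$ is the \emph{generalized right eigenvector} of~$\bsigma$ if $\bigcap_n M_{[0,n)}\RR_{\ge0}^d=\RR_{\ge0}\bu$.

\begin{definition}[Pisot condition]
An ergodic $\Sigma$-invariant Borel probability measure~$\nu$ on~$\cS_d^\NN$ satisfies the \emph{Pisot condition} if $\log\|M_0\|$ is integrable and the Lyapunov exponents $\vartheta_1\ge\dots\ge\vartheta_d$ of the cocycle $\bsigma\mapsto\tr{M_0}$ satisfy $\vartheta_1>0>\vartheta_2$.
\end{definition}

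In this situation, Oseledets' theorem \cite[Theorem~3.4.1]{Arn98} says that, for almost every~$\bsigma$, the vectors~$\bv$ for which $\|\tr{M_{[0,n)}}\bv\|$ decays exponentially form a hyperplane of~$\RR^d$.

\subsection{Continued fraction algorithms}
A \emph{positive continued fraction algorithm} $(\Delta,T,A,\nu)$ consists of a set $\Delta\subset\RR^d$ of probability vectors, a measurable map~$A$ from~$\Delta$ to the nonnegative matrices in $\mathrm{GL}(d,\ZZ)$, the map
\[
T:\Delta\to\Delta,\qquad T\bx=\tr{A}(\bx)^{-1}\bx\,/\,\|\tr{A}(\bx)^{-1}\bx\|,
\]
and an ergodic $T$-invariant probability measure~$\nu$. The Pisot condition is defined as above, for the cocycle~$A$. A \emph{substitution selection} is a map $\varphi:\Delta\to\cS_d$ with $M_{\varphi(\bx)}=\tr{A}(\bx)$, and we put $\bphi(\bx)=(\varphi(T^n\bx))_{n\in\NN}$. The selection is \emph{faithful} if $\varphi(\bx)$ depends only on~$A(\bx)$; it is then measurable.

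\subsection{Natural codings and Rauzy fractals}
Let $R_{\bt}$ be the translation by $\bt=(t_1,\dots,t_{d-1})$ on~$\TT^{d-1}$. By the Kronecker--Weyl theorem, it is minimal and uniquely ergodic if $1,t_1,\dots,t_{d-1}$ are rationally independent.

\begin{definition}[Natural coding]\label{d:nc}
Sets $\cF_1,\dots,\cF_d\subset\RR^{d-1}$ form a \emph{natural partition} for~$R_{\bt}$ if
\begin{itemize}
\item their union~$\cF$ has measure~$1$, and $\cF+\ZZ^{d-1}=\RR^{d-1}$;
\item their boundaries and pairwise intersections are null sets, and each $\cF_i$ is the closure of its interior~$\mathring\cF_i$;
\item there are vectors $\bt_i\equiv\bt\pmod{\ZZ^{d-1}}$ with $\cF_i+\bt_i\subset\cF$.
\end{itemize}
For a word $v=v_0\cdots v_{r-1}$, the set of points with itinerary~$v$ under the exchange of domains is
\[
U(v)=\{\bx : \bx+\bt_{v_0}+\dots+\bt_{v_{k-1}}\in\mathring\cF_{v_k}\text{ for }0\le k<r\}.
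\]
A shift~$X$ is a \emph{natural coding} of~$R_{\bt}$ with respect to this partition if its language is $\{v:U(v)\ne\emptyset\}$ and $\bigcap_r\overline{U(x_0\cdots x_r)}$ is a single point for each $x\in X$. The coding is \emph{bounded} if $\cF$ is bounded.
\end{definition}

Let $\bone=(1,\dots,1)$, $H=\bone^\perp$, $\Lambda=\ZZ^d\cap H$, and $B_r=\{\bt\in H:\|\bt\|\le r\}$. The map~$\pi'$ that deletes the last coordinate sends $H$ onto~$\RR^{d-1}$ and $\Lambda$ onto~$\ZZ^{d-1}$. Let $\lambda$ be the Lebesgue measure on~$H$ for which $\Lambda$ has covolume~$1$. For a probability vector~$\bu$, the projection onto~$H$ along~$\bu$ is $\pi_{\bu}\bx=\bx-\langle\bone,\bx\rangle\bu$. It has norm at most~$2$, and
\begin{equation}\label{e:det}
\lambda\big([0,1]\,\pi_{\bu}\by_1+\dots+[0,1]\,\pi_{\bu}\by_{d-1}\big)=|\det(\bu,\by_1,\dots,\by_{d-1})|\qquad(\by_k\in\RR^d).
\end{equation}

\begin{definition}[Rauzy fractal]
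If $\bsigma$ has the generalized right eigenvector~$\bu$, then the \emph{subtile} of a word~$v$ is
\[
\cR_{\bsigma}(v)=\overline{\{\pi_{\bu}\bl(p): pv\preceq\sigma_{[0,n)}(j)\text{ for infinitely many }(n,j)\in\NN\times\cA\}},
\]
and the \emph{Rauzy fractal} is $\cR_{\bsigma}=\bigcup_{i\in\cA}\cR_{\bsigma}(i)$.
\end{definition}

\section{Main results}\label{s:results}

\begin{theorem}\label{t:main}
Let $\nu$ be an ergodic $\Sigma$-invariant Borel probability measure on~$\cS_d^\NN$ that satisfies the Pisot condition. Then $\nu$-almost every~$\bsigma$ has a generalized right eigenvector~$\bu$, the translation by~$\pi'(\bu)$ on~$\TT^{d-1}$ is minimal, and $(X_{\bsigma},\Sigma)$ is a bounded natural coding of it with respect to $\{-\pi'\cR_{\bsigma}(i):i\in\cA\}$. Moreover, $(X_{\bsigma},\Sigma)$ is minimal, uniquely ergodic, and measurably conjugate to this translation. In particular, it has purely discrete spectrum.
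\end{theorem}

\begin{corollary}\label{c:mcf}
Let $(\Delta,T,A,\nu)$ be a positive continued fraction algorithm that satisfies the Pisot condition, and let $\varphi$ be a measurable substitution selection. For $\nu$-almost every~$\bx$, the conclusions of Theorem~\ref{t:main} hold for $\bsigma=\bphi(\bx)$, with $\bu=\bx$. The map~$\bphi$ is an isomorphism from $(\Delta,T,\nu)$ to $(\bphi(\Delta),\Sigma,\nu\circ\bphi^{-1})$.
\end{corollary}

\begin{remark}\label{r:four}
Theorem~3.5 of \cite{BST23} follows from Theorem~\ref{t:main} by viewing a measure on a shift-invariant set $D\subset\cS_d^\NN$ as a measure on~$\cS_d^\NN$. Theorem~3.1 of \cite{BST23} follows from Corollary~\ref{c:mcf}. Theorems~3.3 and~3.6 of that paper provide substitutions for a $k$-fold acceleration. They follow with $k=1$, by assigning to each matrix any substitution with that incidence matrix. The converse result \cite[Theorem~3.8]{BST23} on bounded remainder sets is a separate statement, which we do not reprove.
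\end{remark}

\section{Preparations for the proof of the main theorem}\label{s:prep}

\subsection{Summable directive sequences}
Call $\bsigma$ \emph{summable} if there is a probability vector~$\bu$ for which
\[
\varepsilon_n=\sum_{k\ge n}\|\pi_{\bu}M_{[0,k)}\|\,\|M_k\|
\]
is finite. Then $\varepsilon_n\to0$ and $\|\pi_{\bu}M_{[0,n)}\|\to0$.

\begin{lemma}\label{l:summable}
Under the Pisot condition, almost every $\bsigma$ is summable.
\end{lemma}

\begin{proof}
Let $\bu$ be an accumulation point of $M_{[0,n)}\be_1/\|M_{[0,n)}\be_1\|$. For $\bv$ in the Oseledets hyperplane, we have $\langle\bv,M_{[0,n)}\be_1\rangle\to0$, so this hyperplane is~$\bu^\perp$. It contains the rows of~$\pi_{\bu}$, hence $\|\pi_{\bu}M_{[0,n)}\|$ decays exponentially. On the other hand, $\log\|M_n\|=o(n)$ almost surely by Birkhoff's theorem.
\end{proof}

\begin{lemma}\label{l:u}
If $\bsigma$ is summable, then $\bu$ is its generalized right eigenvector, the coordinates of~$\bu$ are rationally independent, and $M_{[0,n)}$ is positive for all large~$n$.
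\end{lemma}

\begin{proof}
By compactness, the nested cones $M_{[0,n)}\RR_{\ge0}^d$ share a nonzero vector. If $\bx=M_{[0,n)}\by$ with $\by\ge\bzero$, then $\|\by\|\le\|\bx\|$, so $\|\pi_{\bu}\bx\|\le\|\pi_{\bu}M_{[0,n)}\|\,\|\bx\|$. Thus the intersection of the cones is $\RR_{\ge0}\bu$.

If $\bz\in\ZZ^d$ is orthogonal to~$\bu$, then the integers $\langle\bz,M_{[0,n)}\be_j\rangle=\langle\bz,\pi_{\bu}M_{[0,n)}\be_j\rangle$ tend to~$0$. They vanish for all~$j$ when $n$ is large, so $\bz=\bzero$. In particular, $\bu$ is positive. Hence $M_{[0,n)}\be_j=\|M_{[0,n)}\be_j\|\,\bu+o(1)$ is eventually positive.
\end{proof}

For summable~$\bsigma$, write $\bu=\theta_nM_{[0,n)}\bu^{(n)}$ with $\theta_n>0$ and a probability vector~$\bu^{(n)}$. Let $P_n:H\to H$ be the restriction of $\pi_{\bu}M_{[0,n)}$. Since $\pi_{\bu}M_{[0,n)}\bu^{(n)}=\bzero$, and by~\eqref{e:det},
\begin{equation}\label{e:P}
P_n\pi_{\bu^{(n)}}=\pi_{\bu}M_{[0,n)},\qquad |\det P_n|=\theta_n,\qquad \|P_n\|\to0,\qquad\theta_n\to0.
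\end{equation}
As $\pi_{\bu^{(n)}}M_{[n,k)}=P_n^{-1}\pi_{\bu}M_{[0,k)}$, the sequence $\Sigma^n\bsigma$ is summable, with the vector~$\bu^{(n)}$. By Lemma~\ref{l:u} for these shifted sequences, each word of~$L_{\bsigma}$ occurs in all $\sigma_{[0,n)}(j)$ once $n$ is large. It therefore occurs in every sufficiently long word of~$L_{\bsigma}$. Thus $X_{\bsigma}$ is nonempty and minimal, with language~$L_{\bsigma}$. We abbreviate $X_n=X_{\Sigma^n\bsigma}$ and $\cR_n=\cR_{\Sigma^n\bsigma}$.

\subsection{Rauzy fractals as images of the shift}
For each~$n$, we have
\begin{equation}\label{e:pieces}
X_{\bsigma}=\bigcup_{j\in\cA,\ p\prec\sigma_{[0,n)}(j)}X(n,p,j),\qquad X(n,p,j)=\{\Sigma^{|p|}\sigma_{[0,n)}(y):y\in X_n,\ y_0=j\},
\end{equation}
because the union is a nonempty closed invariant subset of~$X_{\bsigma}$.

\begin{lemma}\label{l:phi}
If $\bsigma$ is summable, then there is a continuous map $\phi:X_{\bsigma}\to H$ such that
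\[
\phi(\Sigma x)=\phi(x)+\pi_{\bu}\be_{x_0},\qquad \phi([v])=\cR_{\bsigma}(v),\qquad \phi(X(n,p,j))=\pi_{\bu}\bl(p)+P_n\cR_n(j).
\]
\end{lemma}

\begin{proof}
By compactness, there are $\omega^{(n)}\in X_n$ with $\omega^{(n)}=\sigma_n(\omega^{(n+1)})$ for all~$n$. A prefix~$p$ of~$\omega^{(n)}$ is a proper prefix of $\sigma_{[n,N)}(\omega^{(N)}_0)$ for all large~$N$. It can thus be written as $\sigma_{[n,N-1)}(p_{N-1})\cdots\sigma_n(p_{n+1})\,p_n$ with $|p_k|\le\|M_k\|$, which gives
\begin{equation}\label{e:prefix}
\|\pi_{\bu}M_{[0,n)}\bl(p)\|\le\varepsilon_n.
\end{equation}

Consider the map $(x,\bt)\mapsto(\Sigma x,\bt+\pi_{\bu}\be_{x_0})$ on $X_{\bsigma}\times H$. The orbit of $(\omega^{(0)},\bzero)$ is bounded by~\eqref{e:prefix}, so there is a compact minimal set~$G$. It projects onto~$X_{\bsigma}$. If $(x,\bt)$ and $(x,\bt+\bs)$ lie in~$G$, then the translate of~$G$ by~$\bs$ is a minimal set that meets~$G$. It equals~$G$, which forces $\bs=\bzero$. Hence $G$ is the graph of a continuous map~$\phi$ satisfying the first identity. We subtract a constant to get $\phi(\omega^{(0)})=\bzero$.

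Define $\phi_n$ on~$X_n$ in the same way, with $\phi_n(\omega^{(n)})=\bzero$. For $y$ in the orbit of~$\omega^{(n)}$, \eqref{e:P} and~\eqref{e:prefix} give $\phi(\sigma_{[0,n)}(y))=P_n\phi_n(y)\in B_{\varepsilon_n}$. This orbit is dense, so
\begin{equation}\label{e:phin}
\phi(\Sigma^{|p|}\sigma_{[0,n)}(y))=\pi_{\bu}\bl(p)+P_n\phi_n(y)\in\pi_{\bu}\bl(p)+B_{\varepsilon_n}\qquad(y\in X_n,\ p\prec\sigma_{[0,n)}(y)).
\end{equation}
If $pv\preceq\sigma_{[0,n)}(j)$, then \eqref{e:phin} with $y_0=j$ puts $\pi_{\bu}\bl(p)$ within $\varepsilon_n$ of the compact set $\phi([v])$. Thus $\cR_{\bsigma}(v)\subset\phi([v])$. Conversely, the points $\Sigma^{|p|}\omega^{(0)}$ with $pv\prec\omega^{(0)}$ are dense in~$[v]$, and their images $\pi_{\bu}\bl(p)$ lie in~$\cR_{\bsigma}(v)$. This proves the second identity. The third follows from~\eqref{e:phin} and the second identity for~$\phi_n$.
\end{proof}

The subtiles are therefore compact, and \eqref{e:pieces} gives the \emph{set equation}
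\begin{equation}\label{e:set}
\cR_{\bsigma}(i)=\bigcup_{(p,j):\ pi\preceq\sigma_{[0,n)}(j)}\big(\pi_{\bu}\bl(p)+P_n\cR_n(j)\big).
\end{equation}
The vectors $\pi_{\bu}\be_i$ all define the same translation on~$H/\Lambda$. The map $-\pi'$ turns it into the translation by~$\pi'(\bu)$ on~$\TT^{d-1}$, which is minimal by Lemma~\ref{l:u}. The image of $\phi$ in~$H/\Lambda$ is closed and invariant, hence
\begin{equation}\label{e:cover}
\cR_{\bsigma}+\Lambda=H.
\end{equation}
By Baire's theorem, some $\cR_{\bsigma}(i)$ has nonempty interior.

\subsection{Volumes of the subtiles}
We write $\chi_E$ for the indicator function of a set~$E$.

\begin{lemma}\label{l:vol}
Under the Pisot condition, for almost every~$\bsigma$ there is $q>0$ such that the following assertions hold for all $n\in\NN$.
\begin{itemize}
\item[(i)] $\lambda(\cR_n(j))=q\,u^{(n)}_j$ for all $j\in\cA$.
\item[(ii)] The union in~\eqref{e:set} is disjoint in measure for all $i\in\cA$.
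\item[(iii)] $\sum_j\chi_{\cR_n(j)}=\sum_j\chi_{\cR_n(j)+\pi_{\bu^{(n)}}\be_j}$ almost everywhere.
\end{itemize}
\end{lemma}

\begin{proof}
The vector $\bu=\lim_n M_{[0,n)}\be_1/\|M_{[0,n)}\be_1\|$ is a Borel function of~$\bsigma$. By the definition of the subtiles, the set $\{(\bsigma,\bt):\bt\in\cR_{\bsigma}(i)\}$ is then Borel as well. Thus
\[
q(\bsigma)=\max_{i\in\cA}\lambda(\cR_{\bsigma}(i))/u_i\in(0,\infty)
\]
is measurable. By \eqref{e:set} and~\eqref{e:P},
\begin{equation}\label{e:vol}
\lambda(\cR_{\bsigma}(i))\le\theta_n\sum_j(M_{[0,n)})_{ij}\,\lambda(\cR_n(j))\le q(\Sigma^n\bsigma)\,\theta_n\sum_j(M_{[0,n)})_{ij}\,u^{(n)}_j=q(\Sigma^n\bsigma)\,u_i.
\end{equation}
Hence $q(\bsigma)\le q(\Sigma^n\bsigma)$. As $\nu$ is invariant, equality holds almost surely.

For a letter~$i$ that attains the maximum, \eqref{e:vol} is then a chain of equalities. This gives~(i) whenever $M_{[0,n)}$ is positive, so for all large~$n$. Almost every orbit thus visits the set where (i) fails for $n=0$ only finitely often. By Poincar\'e recurrence this set is null, and (i) holds almost surely for all~$n$. Now \eqref{e:vol} is a chain of equalities for every~$i$, which proves~(ii).

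By invariance of~$\nu$, it suffices to prove (iii) for $n=0$. Put $g_j=\chi_{P_k\cR_k(j)}$ and use~(ii) at level~$k$. The sum over the prefixes of each $\sigma_{[0,k)}(j)$ telescopes, so that
\[
\sum_i\big(\chi_{\cR_{\bsigma}(i)}-\chi_{\cR_{\bsigma}(i)+\pi_{\bu}\be_i}\big)=\sum_j\big(g_j-g_j(\,\cdot-\pi_{\bu}M_{[0,k)}\be_j)\big)\quad\text{a.e.}
\]
The right side has $L^1$-norm at most $2q\theta_k$, which tends to~$0$.
\end{proof}

\section{Proofs of the main results}\label{s:proofs}

\subsection{Linear relations between translates}\label{s:translates}
No substitutions occur in this subsection. Let $\bu$ be a probability vector with rationally independent coordinates, and write $\pi=\pi_{\bu}$. For $\bz\in\ZZ^d$ and a function~$f$ on~$H$, put
\[
Y^{\bz}f=f(\,\cdot-\pi\bz),\qquad Y_j=Y^{\be_j}.
\]
In this way, Laurent polynomials $c=\sum_{\bz}c(\bz)Y^{\bz}$ act on functions. Identities between functions are meant almost everywhere. Let $C$ be a positive integer, and let $f_1,\dots,f_d$ be indicator functions of measurable subsets of~$B_C$ such that, for some $q>0$,
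\begin{equation}\label{e:hyp}
\int f_j\,\mathrm{d}\lambda=q\,u_j\quad(j\in\cA)\qquad\text{and}\qquad\sum_{j\in\cA}(1-Y_j)f_j=0.
\end{equation}
An integer vector is \emph{primitive} if its coordinates have greatest common divisor~$1$. For a positive primitive $\bw\in\ZZ^d$, define the \emph{discrete hyperplane}
\[
\Gamma_{\bw}=\{(\bz,j)\in\ZZ^d\times\cA:0\le\langle\bw,\bz\rangle<w_j\}.
\]

\begin{lemma}\label{l:indep}\mbox{}
\begin{itemize}
\item[(i)] For each positive primitive~$\bw$, we have $\sum_{(\bz,j)\in\Gamma_{\bw}}Y^{\bz}f_j=q$. In particular, $q$ is an integer.
\item[(ii)] For each $i\in\cA$, the functions $Y^{\bz}f_j$ with $\bz\in\ZZ^d$ and $j\ne i$ are linearly independent over~$\RR$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\bw\in\ZZ^d$ be primitive. By~\eqref{e:det}, $\pi(\ZZ^d\cap\bw^\perp)$ is a lattice in~$H$ of covolume $|\langle\bw,\bu\rangle|\ne0$. Summing the translates of~$f_j$ by this lattice gives a bounded integer-valued function~$\bar f_j$ on the quotient torus, with mean $qu_j/|\langle\bw,\bu\rangle|$. On this torus, $Y^{\bz}$ acts as $V^{\langle\bw,\bz\rangle}$ for a single translation operator~$V$. Since $\pi\ZZ^d$ is dense in~$H$, the $V$-invariant functions are constant.

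(i) The sum in question is $G=\sum_j(1+V+\dots+V^{w_j-1})\bar f_j$. By~\eqref{e:hyp}, we have $(1-V)G=\sum_j(1-V^{w_j})\bar f_j=0$. Thus $G$ equals its mean, which is~$q$.

(ii) Suppose that $\sum_{j\ne i}a_jf_j=0$ for Laurent polynomials~$a_j$ that are not all zero. As the functions are integer-valued, we may take the coefficients to be integers. Choose a primitive~$\bw$ with $w_i\ne0$ such that $\langle\bw,\cdot\rangle$ is injective on the set of exponents that occur. On the torus, we obtain a relation
\[
(1-V)^s\sum_{j\ne i}r_j(V)\bar f_j=0,
\]
where $s\ge0$, the $r_j$ are integer Laurent polynomials in one variable, and some $r_j(1)$ is nonzero. Since $V$ is unitary on~$L^2$, we have $\ker(1-V)^s\subset\ker(1-V)$. Hence $\sum_{j\ne i}r_j(V)\bar f_j$ is a constant $m\in\ZZ$. Taking means gives
\[
q\sum_{j\ne i}r_j(1)\,u_j=m\,|\langle\bw,\bu\rangle|.
\]
This is an integer relation between $u_1,\dots,u_d$. The coefficient of~$u_i$ shows that $m=0$. Then all $r_j(1)$ vanish, a contradiction.
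\end{proof}

The next lemma concerns relations that hold only on a ball. It says that the exponent at the center cannot be strictly lower than all nearby exponents.

\begin{lemma}\label{l:count}
There is $R\ge2$, depending only on $d$ and~$C$, with the following property. Let $i\in\cA$ and $\bw\in\RR^d$. Let $b_j$, $j\ne i$, be Laurent polynomials, and let $Z$ be the set of exponents occurring in them. If $\bz_0\in Z$ and $\sum_{j\ne i}b_jf_j=0$ on $\pi\bz_0+B_R$, then there is $\bz_1\in Z\setminus\{\bz_0\}$ with
\[
\|\pi(\bz_1-\bz_0)\|\le R\qquad\text{and}\qquad\langle\bw,\bz_1\rangle\le\langle\bw,\bz_0\rangle.
\]
\end{lemma}

\begin{proof}
For $r>C$, let $n_-$ be the least number of points that a translate of~$\Lambda$ in~$H$ has in~$B_{r-C}$, and let $n_+$ be the largest number that such a translate has in~$B_{r+C}$. Both are asymptotic to $\lambda(B_r)$ as $r\to\infty$. Fix $r$ such that
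\begin{equation}\label{e:r}
(d-1)\,n_->(d-2)\,n_+,
\end{equation}
and put $R=2(r+C)$.

We may assume that $\bz_0=\bzero$. Suppose that there is no~$\bz_1$. Put $h=\max_{\bz\in Z}|\langle\bone,\bz\rangle|$ and
\[
Q^\pm_N=\{\bz\in\ZZ^d:\|\pi\bz\|\le r\pm C,\ |\langle\bone,\bz\rangle|\le N\}.
\]
Consider the linear map
\[
\Psi:\RR^{Q^+_{N+h}\times(\cA\setminus\{i\})}\to L^1(B_r),\qquad a\mapsto\sum_{\bz,j}a(\bz,j)\,(Y^{\bz}f_j)|_{B_r}.
\]
For $\bz\in Q^-_N$, the function $Y^{\bz}f_j$ vanishes outside~$B_r$. By Lemma~\ref{l:indep}~(ii), the rank of~$\Psi$ is thus at least $(d-1)\,\#Q^-_N$.

For $\by\in Q^+_N$, define a vector~$a_{\by}$ in the domain of~$\Psi$ by $a_{\by}(\bz,j)=b_j(\bz-\by)$. The function $Y^{\by}\sum_jb_jf_j$ vanishes on $\pi\by+B_R\supset B_r$. Its terms with exponent $\bz\notin Q^+_{N+h}$ have $\|\pi\bz\|>r+C$, so each of them vanishes on~$B_r$. Hence $\Psi(a_{\by})=0$.

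The vector~$a_{\by}$ has a nonzero entry at $\bz=\by$. By our supposition, its nonzero entries at $\bz\ne\by$ satisfy $\langle\bw,\bz\rangle>\langle\bw,\by\rangle$. The $a_{\by}$ are therefore linearly independent: in a nontrivial combination, look at the entries at a participating~$\by$ with least $\langle\bw,\by\rangle$. Adding rank and nullity, we get
\[
(d-1)\,\#Q^-_N+\#Q^+_N\le(d-1)\,\#Q^+_{N+h}.
\]
Now $\pi$ maps each level set of $\langle\bone,\cdot\rangle$ in~$\ZZ^d$ bijectively onto a translate of~$\Lambda$. It follows that
\[
(d-1)(2N+1)\,n_-\le(d-2)(2N+1)\,n_++2h(d-1)\,n_+.
\]
For large~$N$, this contradicts~\eqref{e:r}.
\end{proof}

\begin{proposition}\label{p:one}
Let $R$ be as in Lemma~\ref{l:count}, and let $K$ be a positive integer. There is~$\varrho$, depending only on $d$, $C$, and~$K$, with the following property. Let $\bw$ be positive and primitive, put $W=\max_jw_j$, and assume that
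\begin{equation}\label{e:gap}
|\langle\bw,\bz\rangle|\ge W/K\qquad\text{for all }\bz\in\ZZ^d\setminus\{\bzero\}\text{ with }\|\pi\bz\|\le R.
\end{equation}
Let $c_1,\dots,c_d$ be integer Laurent polynomials with $c_j(\bz)=0$ for $(\bz,j)\notin\Gamma_{\bw}$. If $\sum_jc_jf_j=1$ on a ball $\bt_0+B_\varrho$, then $q=1$.
\end{proposition}

\begin{proof}
Put $s=(K+1)(2C+1)$, $\varrho_0=2ds+C+1$, and $\varrho=\varrho_0+2KR+2$. Define
\[
b_{ij}=(1-Y_i)\,c_j-(1-Y_j)\,c_i.
\]
We first show that
\begin{equation}\label{e:closed}
b_{ij}(\bz)=0\qquad\text{whenever }\pi\bz\in\bt_0+B_{\varrho_0}.
\end{equation}
Fix~$i$. By~\eqref{e:hyp}, we have $\sum_{j\ne i}b_{ij}f_j=(1-Y_i)\sum_jc_jf_j$, and this function vanishes on $\bt_0+B_{\varrho-2}$. Every exponent~$\bz$ of the~$b_{ij}$ satisfies $0\le\langle\bw,\bz\rangle<2W$. Suppose that there is an exponent~$\bz_0$ with $\pi\bz_0\in\bt_0+B_{\varrho_0}$. The choice of~$\varrho$ allows us to apply Lemma~\ref{l:count} $2K$ times in succession, which gives exponents $\bz_1,\dots,\bz_{2K}$. By~\eqref{e:gap}, each step lowers $\langle\bw,\cdot\rangle$ by at least $W/K$. Thus $\langle\bw,\bz_{2K}\rangle<0$, a contradiction. This proves~\eqref{e:closed}.

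By Lemma~\ref{l:indep}~(i), we can choose $\bt\in\bt_0+B_1$ such that
\[
I=\{(\bz,j)\in\Gamma_{\bw}:(Y^{\bz}f_j)(\bt)=1\}\qquad\text{satisfies}\qquad\#I=q,\quad\sum_{(\bz,j)\in I}c_j(\bz)=1.
\]
Fix $(\bz',j')\in I$. For $(\bz,j)\in I$, the vector $\by=\bz-\bz'$ satisfies $\|\pi\by\|\le2C$ and $|\langle\bw,\by\rangle|<W$. Applying \eqref{e:gap} to the vectors~$\be_k$ gives $\langle\bw,\bu\rangle\ge W/K$. Since $\by=\langle\bone,\by\rangle\bu+\pi\by$, we obtain $|\langle\bone,\by\rangle|\le K(2C+1)$ and $\|\by\|\le s-1$. The cube
\[
Q=\bz'+\{-s,\dots,s\}^d
\]
therefore contains $\bz$ and $\bz-\be_j$ for all $(\bz,j)\in I$. Moreover, $\pi Q\subset\bt_0+B_{\varrho_0}$.

Label the edge from $\bz-\be_j$ to~$\bz$ by the integer $c_j(\bz)$. Then
\[
b_{ij}(\bz)=\big(c_i(\bz-\be_j)+c_j(\bz)\big)-\big(c_j(\bz-\be_i)+c_i(\bz)\big)
\]
is the circulation around a unit square, and it vanishes on~$Q$ by~\eqref{e:closed}. Hence there is $g:Q\to\ZZ$ with $c_j(\bz)=g(\bz)-g(\bz-\be_j)$ for all edges in~$Q$.

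Split $Q$ into an upper part, where $\langle\bw,\cdot\rangle\ge0$, and a lower part, where $\langle\bw,\cdot\rangle<0$. Each part is connected, since its points can be joined within it to the top or bottom corner of~$Q$, respectively, by monotone paths. The edge from $\bz-\be_j$ to~$\bz$ joins the two parts exactly when $(\bz,j)\in\Gamma_{\bw}$, and all other edges have label~$0$. Thus $g$ is constant on each part, and $c_j(\bz)$ takes the same integer value~$m$ for all $(\bz,j)\in I$. We conclude that $mq=1$, so $q=1$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:main}}
By Lemmas~\ref{l:summable} and~\ref{l:vol}, we may restrict attention to summable sequences that satisfy the conclusions of Lemma~\ref{l:vol}.

\subsubsection*{Step 1: choice of levels}
Choose an integer $C\ge1$ with $\nu\{\bsigma:\cR_{\bsigma}\subset B_C\}>0$, and let $R$ be given by Lemma~\ref{l:count}. For positive integers $m,K$, let $E_{m,K}$ be the set of all~$\bsigma$ with
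\[
\cR_m\subset B_C,\qquad R\,\|\pi_{\bu}M_{[0,m)}\|<\min_iu_i,\qquad\|M_{[0,m)}\|\le K.
\]
Almost surely, the first condition holds for infinitely many~$m$ by ergodicity, and the second holds for all large~$m$. We can thus fix $m,K$ with $\nu(E_{m,K})>0$. For almost every~$\bsigma$, there are then infinitely many~$n$ with $\Sigma^{n-m}\bsigma\in E_{m,K}$.

For such an~$n$, we have $\cR_n\subset B_C$. The vector $\bw=\tr{M_{[0,n)}}\bone$ has the coordinates $w_j=|\sigma_{[0,n)}(j)|$, and it is primitive by unimodularity. We claim that it satisfies~\eqref{e:gap} for $\pi=\pi_{\bu^{(n)}}$. Let $\bz\in\ZZ^d\setminus\{\bzero\}$ with $\|\pi\bz\|\le R$, and put $\by=M_{[n-m,n)}\bz$. Then
\[
\|\by-\langle\bone,\by\rangle\bu^{(n-m)}\|=\|\pi_{\bu^{(n-m)}}M_{[n-m,n)}\,\pi\bz\|<\min_iu^{(n-m)}_i<1.
\]
As $\by$ is a nonzero integer vector, the integer $\langle\bone,\by\rangle$ cannot be zero. The same inequality now shows that all coordinates of~$\by$ are nonzero and have the same sign. Therefore
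\[
|\langle\bw,\bz\rangle|=|\langle\bone,M_{[0,n-m)}\by\rangle|\ge\|M_{[0,n-m)}\|\ge\|M_{[0,n)}\|/K=W/K.
\]

\subsubsection*{Step 2: $q=1$}
Let $\cR_{\bsigma}(i)$ be a subtile with nonempty interior, and let $\varrho$ be given by Proposition~\ref{p:one}. Since $\|P_n\|\to0$, there is a level~$n$ as in Step~1 for which $P_n^{-1}\cR_{\bsigma}(i)$ contains a ball of radius~$\varrho$. We apply Section~\ref{s:translates} to the vector~$\bu^{(n)}$, with
\begin{equation}\label{e:c}
f_j=\chi_{\cR_n(j)},\qquad c_j=\sum_{p:\ pi\preceq\sigma_{[0,n)}(j)}Y^{M_{[0,n)}^{-1}\bl(p)}.
\end{equation}
Condition~\eqref{e:hyp} holds by Lemma~\ref{l:vol}~(i) and~(iii). Since $\langle\bw,M_{[0,n)}^{-1}\bl(p)\rangle=|p|<w_j$, the coefficients $c_j(\bz)$ vanish outside~$\Gamma_{\bw}$. By \eqref{e:P}, \eqref{e:set}, and Lemma~\ref{l:vol}~(ii), $\sum_jc_jf_j$ is the indicator function of $P_n^{-1}\cR_{\bsigma}(i)$. Proposition~\ref{p:one} gives $q=1$.

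\subsubsection*{Step 3: tiling and conjugacy}
Fix $r\ge1$, and let $n$ be arbitrary. The image under~$\phi$ of a piece $X(n,p,j)$ in~\eqref{e:pieces} has measure $\theta_nu^{(n)}_j$, and these measures add up to $\|\theta_nM_{[0,n)}\bu^{(n)}\|=1$. A piece lies in a single cylinder of length~$r$ unless $|p|>|\sigma_{[0,n)}(j)|-r$. There are at most~$r$ such exceptions for each~$j$, and each meets at most $d^r$ cylinders. Thus $\sum_{|v|=r}\lambda(\cR_{\bsigma}(v))\le1+rd^r\theta_n$. Letting $n\to\infty$ gives
\begin{equation}\label{e:sum}
\sum_{|v|=r}\lambda(\cR_{\bsigma}(v))\le1.
\end{equation}
By~\eqref{e:cover}, the compact sets $\cR_{\bsigma}(v)+\bz$ with $|v|=r$ and $\bz\in\Lambda$ form a locally finite covering of~$H$. By~\eqref{e:sum}, their pairwise intersections are null. A boundary point of one of them belongs to another one, so their boundaries are null as well.

Let $\mu$ be an invariant probability measure on~$X_{\bsigma}$. The map $\bar\phi=\phi\bmod\Lambda$ sends~$\mu$ to the Haar measure, because the translation is uniquely ergodic. Hence $\mu([v])\le\lambda(\cR_{\bsigma}(v))$, and \eqref{e:sum} forces equality for all~$v$. In particular, $\mu$ is unique. Two distinct points of~$X_{\bsigma}$ lie in different cylinders of some length~$r$. If they have the same image under~$\bar\phi$, this image comes from one of the countably many null intersections above. So $\bar\phi$ is injective on a Borel set of full measure, and it is a measurable conjugacy with the translation.

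\subsubsection*{Step 4: the natural coding}
For $v\in L_{\bsigma}$, minimality gives $\lambda(\cR_{\bsigma}(v))=\mu([v])>0$. As its boundary is null, $\cR_{\bsigma}(v)$ has nonempty interior. For $x\in[v]$, the sets $\cR_{\bsigma}(x_0\cdots x_r)$ shrink to~$\phi(x)$ by continuity of~$\phi$. Hence $\cR_{\bsigma}(v)$ is the closure of its interior. Also, $\cR_{\bsigma}(i)+\pi_{\bu}\be_i=\phi(\Sigma[i])\subset\cR_{\bsigma}$. Identify $H$ with~$\RR^{d-1}$ by~$-\pi'$. The sets $\cF_i=\cR_{\bsigma}(i)$ then form a bounded natural partition for the translation by~$\pi'(\bu)$, with $\bt_i=\pi_{\bu}\be_i$.

It remains to determine $U(v)$ for a nonempty word~$v$. Since $\cR_{\bsigma}(v)+\bt_{v_0}+\dots+\bt_{v_{k-1}}\subset\cF_{v_k}$, the interior of $\cR_{\bsigma}(v)$ lies in~$U(v)$. Conversely, a point of~$U(v)$ equals $\phi(x)$ for some $x\in X_{\bsigma}$. We have $\mathring\cF_i\cap\cF_j=\emptyset$ for $i\ne j$, because $\cF_j$ is the closure of its interior and $\cF_i\cap\cF_j$ is null. As $\phi(\Sigma^kx)\in\cF_{x_k}$, induction on~$k$ gives $x_k=v_k$ for all $k<|v|$. Therefore
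\[
\overline{U(v)}=\cR_{\bsigma}(v)=\phi([v]).
\]
It follows that $U(v)\ne\emptyset$ exactly when $v\in L_{\bsigma}$, and that $\bigcap_r\overline{U(x_0\cdots x_r)}=\{\phi(x)\}$ for all $x\in X_{\bsigma}$. \qed

\subsection{Proof of Corollary~\ref{c:mcf}}
The measure $\nu\circ\bphi^{-1}$ is invariant and ergodic, and it satisfies the Pisot condition. Theorem~\ref{t:main} thus applies to $\bphi(\bx)$ for almost every~$\bx$. The vector~$\bx$ is a positive multiple of $M_{[0,n)}T^n\bx$ for each~$n$, so $\bu=\bx$. In particular, $\bsigma\mapsto\bu$ is almost everywhere a measurable inverse of~$\bphi$. \qed

\section{Examples}\label{s:ex}

\subsection{Substitutions}
Let $\tau\in\cS_d$ be such that the characteristic polynomial of~$M_\tau$ is the minimal polynomial of a Pisot number. For the point mass at the constant sequence~$(\tau)$, the Lyapunov exponents are the logarithms of the moduli of the eigenvalues of~$M_\tau$. The Pisot condition holds, so Theorem~\ref{t:main} applies to~$\tau$.

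To see the objects of Section~\ref{s:translates} in a small case, let $\tau$ be the Fibonacci substitution $1\mapsto12$, $2\mapsto1$, and take $n=3$, $i=1$ in~\eqref{e:c}. From $\tau^3(1)=12112$ and $\tau^3(2)=121$, we get $\bw=(5,3)$ and
\[
c_1=1+Y_1Y_2^{-1}+Y_2,\qquad c_2=1+Y_1Y_2^{-1},\qquad b_{12}=Y_2^2-Y_1^2Y_2^{-1}.
\]
The set $P_3^{-1}\cR_{(\tau)}(1)$ is an interval made of five tiles. All terms of~$b_{12}$ cancel except for one at each end of this interval. Equation~\eqref{e:closed} says that such cancellation always takes place deep inside a subtile.

\subsection{Classical algorithms}
The Pisot condition is known for the Cassaigne--Selmer and Jacobi--Perron algorithms with $d=3$ and for the Brun algorithm with $d=4$, each with its absolutely continuous invariant measure; see \cite[Section~6]{BST23} and the references there. Corollary~\ref{c:mcf} recovers the natural codings of translations on $\TT^2$ and~$\TT^3$ obtained in that paper. It does so for every measurable substitution selection, and no periodic point has to be tested.

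\end{document}
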